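\documentclass[]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hO}{\widehat{\Omega}}

\title{Scaling Limit of Jack Measures and a Borodin--Okounkov Formula for the Sine-$\beta$ Process for All $\beta>0$}
\author{Claude}
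\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Jack measures converge under the microscopic scaling, for every value of the Jack parameter and every symbol in $H^{1/2}(\R)$. This answers a question of Gorbunov. The limit has finitely many particles, arranged in packets of fixed composition, if the parameter is rational; otherwise it is empty or infinite. For every $\beta>0$ we then express the Laplace functional of the sine-$\beta$ process as the Szeg\H{o} Gaussian factor times the mean of an explicit product over the limiting particles. For $\beta<2$ this gives the exact order of the remainder in the Szeg\H{o} theorem for each real function in $H^{1/2}(\R)$.
\end{abstract}

\section{Introduction}
\subsection{The scaling limit of Jack measures}
Fix $\beta>0$ and put $\alpha=2/\beta$, $\theta=\beta/2$. The circular $\beta$-ensemble consists of $n$ points $z_j=e^{it_j}$, $t_j\in(-\pi,\pi]$, with joint density proportional to $\prod_{j<k}\abs{z_j-z_k}^\beta$. Its expectation is denoted by $\E^n_\beta$.

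A real function $u(t)=\sum_ju_je^{ijt}$ with $\sum_j\abs{j}\abs{u_j}^2<\infty$ defines a probability measure on partitions, the \emph{Jack measure} with symbol $u$:
\begin{equation}\label{eq:jackmeasure}
\mathcal{M}_u(\lambda)=e^{-\alpha\sum_{j\ge1}j\abs{u_j}^2}\,\frac{\abs{P_\lambda(\rho)}^2}{\norm{P_\lambda}^2},\qquad p_j(\rho)=\alpha ju_j.
\end{equation}
Here $P_\lambda$ are the Jack polynomials and $p_j$ are the power sums; see Subsection~\ref{ssec:jack}. Generalizing a theorem of Gessel \cite{Ge}, Gorbunov \cite[Theorem 1.2]{Go} showed for $\beta\le2$ that
\begin{equation}\label{eq:gessel}
\E^n_\beta\prod_{j=1}^ne^{u(t_j)-u_0}=e^{\alpha\sum_{j\ge1}j\abs{u_j}^2}\sum_\lambda\mathcal{M}_u(\lambda)\A_\lambda(n),
\end{equation}
where $\A_\lambda(n)=0$ if $\lambda$ has more than $n$ rows, and otherwise
\[
\A_\lambda(n)=\prod_{(i,j)\in\lambda}\left(1-\frac{\alpha-1}{n+j\alpha-i}\right).
\]
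For $u(t)=f(nt)$ the left-hand side of \eqref{eq:gessel} tends to the Laplace functional of the sine-$\beta$ process. Gorbunov asked \cite[Question 6.2]{Go} whether the random partition on the right, divided by $n$, has a limit as well. The answer was known for $\alpha=1$, where the measure is determinantal.

For a real function $f\in H^{1/2}(\R)$ we write
\[
\hat f(k)=\frac1{2\pi}\int_\R f(x)e^{-ikx}dx,\qquad \sigma(f)=\alpha\int_0^\infty k\abs{\hat f(k)}^2dk.
\]
Symbols $u^\eps$, $\eps>0$, are said to \emph{approximate} $f$ if
\begin{equation}\label{eq:approx}
\sum_{j\ge1}\sqrt{j/\eps}\;u^\eps_j\,\mathbf 1_{((j-1)\eps,j\eps]}(k)\to\sqrt k\,\hat f(k)\quad\text{in }L^2(\R_+)\text{ as }\eps\to0.
\end{equation}
The basic example is $u^\eps(t)=f(t/\eps)$ with $f\in C_c^\infty(\R)$, when $u^\eps_j=\eps\hat f(j\eps)$.

Let $\Omega$ be the space of pairs $\omega=(a,b)$ of non-increasing summable sequences of non-negative numbers, with the $\ell^1$ metric. Put $\delta=\sum a_i+\sum b_j$. The transpose of $\lambda$ is denoted by $\lambda'$.

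\begin{theorem}\label{th:limit}
Let $\alpha>0$, let $f\in H^{1/2}(\R)$ be real, and let $u^\eps$ approximate $f$. The law of $(\eps\lambda,\eps\lambda')$ under $\mathcal{M}_{u^\eps}$ converges weakly, as $\eps\to0$, to a probability measure $\M_f$ on $\Omega$ that depends only on $\alpha$ and $f$. The map $f\mapsto\M_f$ is continuous in total variation. Under $\M_f$, the variable $\delta$ is compound Poisson with L\'evy measure $\alpha k\abs{\hat f(k)}^2dk$ on $\R_+$.
\end{theorem}

\begin{remark}
The question in \cite{Go} concerns the configuration $\{\eps(\lambda_j-\alpha j)\}$. By Theorem~\ref{th:limit}, its restriction to $(0,\infty)$ converges to the point process $\{a_i:a_i>0\}$. On the negative half-line the configuration becomes dense, and the defects in it, which correspond to the columns of $\lambda$, converge to $\{-\alpha b_j:b_j>0\}$.
\end{remark}

We call the non-zero $a_i$ \emph{particles} and the non-zero $b_j$ \emph{holes}. Their number depends on the arithmetic nature of $\alpha$.

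\begin{theorem}\label{th:packets}
The following holds $\M_f$-almost surely.
\begin{itemize}
\item If $\alpha=q/p$ with $p,q$ coprime, then there are exactly $qK$ particles and $pK$ holes, for a finite random integer $K\ge0$.
\item If $\alpha$ is irrational, then either $\omega=0$, which has probability $e^{-\sigma(f)}$, or the total number of particles and holes is infinite.
\end{itemize}
\end{theorem}

Theorems \ref{th:limit} and \ref{th:packets} are proved in Subsection \ref{ssec:fock}. The proof is constructive: formula \eqref{eq:explicit} below determines $\M_f$.

Jack measures have been studied in other regimes by Moll \cite{Mo}, who obtained limit shapes and Gaussian fluctuations, and by Xu \cite{Xu}, who treated the soft edge. In those works the size of the diagram is spread over a growing number of rows and columns. Here single rows and columns carry positive fractions of it, as for the $z$-measures of Kerov \cite{Ke} and of Borodin and Olshanski \cite{BOl}. Our method reduces an arbitrary symbol to the growth process of the $z$-measures at the degenerate point $z=z'=0$. The reduction uses a M\"obius change of variables, whose generator is Kerov's raising operator (see \cite{Ok}).

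The case of one packet is familiar in physics from the form factors of the density in the Calogero--Sutherland model at rational coupling, computed by Ha \cite{Ha} and by Lesage, Pasquier and Serban \cite{LPS}. For $\alpha=1$, a similar splitting occurs in the work of Kerov, Olshanski and Vershik \cite{KOV} at integer $z$.

\subsection{The Borodin--Okounkov formula for the sine-$\beta$ process}
Killip and Stoiciu \cite{KS} proved that the configuration $\{nt_j\}$ converges in law. The limit is the sine-$\beta$ process, constructed independently by Valk\'o and Vir\'ag \cite{VV}. We write $\E_\beta$ for its expectation and
\[
\overline S_f=\sum_xf(x)-\frac1{2\pi}\int_\R f(x)dx
\]
for the centered sum over its points. For $\beta\le2$, both $\overline S_f$ and $\E_\beta e^{\overline S_f}$ extend continuously from $C_c^\infty(\R)$ to $H^{1/2}(\R)$ \cite[Subsection 3.1]{Go}.

For $R>0$ define a function on $\Omega$ by $\A_R(\omega)=0$ if $b_1\ge R$, and otherwise by
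\[
\A_R(\omega)=\prod_i\left(1+\frac{\alpha a_i}R\right)^{\frac1\alpha-1}\prod_j\left(1-\frac{b_j}R\right)^{\alpha-1}.
\]

\begin{theorem}\label{th:BO}
Let $\beta>0$ and let $f\in C_c^\infty(\R)$ be real. For every $R>0$,
\begin{equation}\label{eq:BO}
\E_\beta\, e^{\overline S_{f(\cdot/R)}}=e^{\sigma(f)}\int_\Omega\A_R\,d\M_f.
\end{equation}
For $\beta\le2$ the identity holds for all real $f\in H^{1/2}(\R)$.
\end{theorem}

Theorem \ref{th:BO} is proved in Section \ref{sec:BO}.

For $\beta=2$ the integral is the probability that there is no hole in $[R,\infty)$. This gap probability is the Fredholm determinant in the continuous Borodin--Okounkov formula \cite{BOk,BC}. For general $\beta\le2$, the paper \cite{Go} gives inequalities for the left-hand side of \eqref{eq:BO}. Exact descriptions of another kind are available for the correlation functions: see Qu and Valk\'o \cite{QV} and Assiotis and Najnudel \cite{AN}. They rely on diffusions and on the stochastic zeta function, and not on partitions.

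In \eqref{eq:BO} the measure does not depend on $R$. This has the following consequence.

\begin{corollary}\label{cor:rate}
Let $\beta\le2$, let $f\in H^{1/2}(\R)$ be real, and put
\[
\Phi_f(R)=e^{-\sigma(f)}\E_\beta\, e^{\overline S_{f(\cdot/R)}},\qquad I_f(R)=\int_0^\infty\min\Big(1,\frac kR\Big)k\abs{\hat f(k)}^2dk.
\]
Then $\Phi_f$ is non-decreasing and tends to $1$. If $\beta<2$, there are constants $c_\beta,C_\beta>0$ such that
\[
c_\beta e^{-\sigma(f)}I_f(R)\le1-\Phi_f(R)\le C_\beta I_f(R),\qquad R>0.
\]
\end{corollary}

Thus for $\beta<2$ the rate $O(1/R)$, obtained in \cite{Go} for $f\in H^1(\R)$, holds for no other $f$. It cannot be improved for any $f\ne0$.

Corollary \ref{cor:rate} is proved in Subsection \ref{ssec:small}.

\subsection{Structure of the paper}
Subsection~\ref{ssec:jack} lists the results on Jack polynomials that we quote. Subsection~\ref{ssec:growth} studies a growth process of Young diagrams, and Subsection~\ref{ssec:fock} deduces Theorems~\ref{th:limit} and~\ref{th:packets} from it. Theorem~\ref{th:BO} is established in Subsection~\ref{ssec:small} for $\beta\le2$. The case $\beta>2$, in which $\A_R$ is unbounded, occupies Subsection~\ref{ssec:large} and requires an estimate proved in Section~\ref{sec:moments}.

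\section{Proof of Theorem \ref{th:limit} and Theorem \ref{th:packets}}

\subsection{Jack polynomials}\label{ssec:jack}
\textbf{Notation}

The algebra $\Lambda=\mathbb C[p_1,p_2,\dots]$ carries the Hermitian product in which the monomials $\prod_jp_j^{m_j}$ are orthogonal, with squared norms $\prod_j(\alpha j)^{m_j}m_j!$. Its completion is $\overline\Lambda$. The monic Jack polynomials $P_\lambda$ form an orthogonal basis. The \emph{content} of the box $\square=(i,j)$ is
\[
c(\square)=(j-1)-\theta(i-1).
\]
For $\mu\subset\lambda$, let $[\lambda/\mu]$ be the product of the contents of the boxes of $\lambda/\mu$. With $\mathsf a=\lambda_i-j$ and $\mathsf l=\lambda'_j-i$ the arm and the leg of a box, put
\[
H_\lambda=\prod_{\square\in\lambda}(\mathsf a+\theta\mathsf l+1),\qquad H'_\lambda=\prod_{\square\in\lambda}(\mathsf a+\theta\mathsf l+\theta).
\]
Then $\norm{P_\lambda}^2=H_\lambda/H'_\lambda$, and the Pieri rule reads
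\[
p_1P_\lambda=\sum_\square\psi(\lambda,\square)P_{\lambda+\square},\qquad\psi(\lambda,\square)>0,
\]
the sum being over the boxes that can be added to $\lambda$ \cite[VI.10]{Ma}. Moreover, $P_\lambda$ is an eigenfunction, with eigenvalue $\sum_{\square\in\lambda}c(\square)$, of the Laplace--Beltrami operator \cite{St}
\[
\frac12\sum_{i,j}ij\,p_{i+j}\partial_i\partial_j+\frac\theta2\sum_{i,j}(i+j)p_ip_j\partial_{i+j}+\frac{1-\theta}2\sum_ii(i-1)p_i\partial_i,
\]
where $\partial_i=\partial/\partial p_i$. Its commutator with $p_1$ is the derivation $L=\sum_jjp_{j+1}\partial_j$. Hence
\begin{equation}\label{eq:L}
LP_\lambda=\sum_\square c(\square)\psi(\lambda,\square)P_{\lambda+\square}.
\end{equation}

\textbf{Shifted Jack polynomials}

The shifted Jack polynomials $P^*_\mu$ are functions on partitions \cite{KnS,OO}. They form a basis of a filtered algebra, and the top-degree term of $P^*_\mu$ is $P_\mu$. One has $P^*_\mu(\mu)=H_\mu$, and $P^*_\mu(\lambda)=0$ unless $\mu\subset\lambda$. By \cite[Section 5]{OO},
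\begin{equation}\label{eq:OO}
\frac{p_1^r}{r!}P_\mu=\sum_{\abs\lambda=\abs\mu+r}\frac{P^*_\mu(\lambda)}{H_\lambda}P_\lambda.
\end{equation}
The vanishing property implies that
\begin{equation}\label{eq:LR}
P^*_\mu P^*_\nu=\sum_{\eta\supset\mu,\ \eta\supset\nu,\ \abs\eta\le\abs\mu+\abs\nu}c^\eta_{\mu\nu}P^*_\eta;
\end{equation}
to see the inclusions, evaluate at a minimal $\eta$ with $c^\eta_{\mu\nu}\ne0$. We also use the monotonicity theorem of Chen and Sahi \cite{CS}:
\begin{equation}\label{eq:mono}
0\le P^*_\mu(\lambda)\le P^*_\mu(\tilde\lambda)\quad\text{if }\lambda\subset\tilde\lambda.
\end{equation}

\textbf{Kerov's transition measure}

Put $\pi(\lambda,\square)=\theta\psi(\lambda,\square)H'_\lambda/H'_{\lambda+\square}$. Kerov \cite{Ke} proved that
\begin{equation}\label{eq:kerov}
G_\lambda(u):=\sum_\square\frac{\pi(\lambda,\square)}{u-c(\square)}=\frac1u\prod_{\square\in\lambda}\left(1+\frac\theta{(u-c(\square)-1)(u-c(\square)+\theta)}\right).
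\end{equation}
Expanding at infinity, we see that $\pi(\lambda,\cdot)$ is a probability distribution under which the content has mean $0$ and variance $\theta\abs\lambda$.

\textbf{The Thoma cone}

Let $\hO$ consist of the triples $(a,b,\delta)$ with $(a,b)\in\Omega$ and
\[
\gamma:=\delta-\sum a_i-\sum b_j\ge0,
\]
with the topology of coordinatewise convergence. We identify $\Omega$ with $\{\gamma=0\}$. By Scheff\'e's lemma, the induced topology on $\Omega$ is the $\ell^1$ topology. The simplex $\hO_1=\{\delta=1\}$ is compact. Elements of $\Lambda$ become continuous functions on $\hO$, separating points, through
\[
p_1(\omega)=\delta,\qquad p_k(\omega)=\sum a_i^k+(-\theta)^{k-1}\sum b_j^k,\quad k\ge2.
\]
A partition is represented by the point $\omega(\lambda)=(\lambda,\lambda',\abs\lambda)$.

\begin{theorem}[{Kerov, Okounkov, Olshanski \cite{KOO}; see also \cite[Section 1]{BOl}}]\label{th:KOO}
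The functions $P_\lambda$ are non-negative on $\hO$. Let $\varphi\ge0$ satisfy $\varphi(\varnothing)=1$ and $\varphi(\lambda)=\sum_\square\psi(\lambda,\square)\varphi(\lambda+\square)$. Give a partition $\lambda$ of $m$ the probability $m!\,\varphi(\lambda)/H_\lambda$. Then the law of $\omega(\lambda)/m$ converges to a probability measure $\z$ on $\hO_1$, and $\varphi(\lambda)=\int P_\lambda\,d\z$.
\end{theorem}

\subsection{A growth process}\label{ssec:growth}
Fix $\eta\ne\varnothing$. Let $\lambda^{(m)}$, $m\ge\abs\eta$, be the Markov chain that starts at $\eta$ and moves from $\lambda$ to $\lambda+\square$ with probability
\[
\frac{c(\square)^2\,\pi(\lambda,\square)}{\theta\abs\lambda}.
\]
Thus $\abs{\lambda^{(m)}}=m$. Denote its law by $\P_\eta$. Multiplying the transition probabilities along a path and summing over paths with the help of \eqref{eq:OO}, we get
\begin{equation}\label{eq:chainlaw}
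\frac{[\lambda/\eta]^2P^*_\eta(\lambda)}{H_\lambda H'_\lambda}=\frac1{H'_\eta}\binom{m-1}{\abs\eta-1}\P_\eta(\lambda^{(m)}=\lambda),\qquad\lambda\supset\eta,\ \abs\lambda=m.
\end{equation}

\begin{proposition}\label{pr:growth}
Under $\P_\eta$, the point $\omega(\lambda^{(m)})/m$ converges almost surely. The law $\z_\eta$ of the limit is concentrated on $\{\gamma=0\}$. Almost surely, if the limit has $k<\infty$ particles and $l<\infty$ holes, then $l=\theta k$.
\end{proposition}

\begin{proof}
\textbf{Convergence.} Fix $r\ge1$ and put $C_m=\sum_{\square\in\lambda^{(m)}}c(\square)^r$. On the circle $\abs u=4(1+\theta)m$, formula \eqref{eq:kerov} gives
\[
uG_{\lambda^{(m)}}(u)=1+\theta\sum_{\square\in\lambda^{(m)}}(u-c(\square))^{-2}+O(m^{-2}).
\]
We multiply by $u^{r+1}$ and integrate over this circle to obtain
\[
\E\big(C_{m+1}-C_m\mid\lambda^{(m)}\big)=\frac{r+1}mC_m+O(m^{r-1}).
\]
So the increments of $C_m/m^{r+1}$ are $O(m^{-1})$, and their conditional means are $O(m^{-2})$. This sequence therefore converges almost surely.

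Every box $(i,j)$ of a diagram of size $m$ satisfies $\min(i,j)\le\sqrt m$. Summing along rows to the right of the diagonal and along columns below it, we find
\[
(r+1)\,C_m/m^{r+1}=p_{r+1}\big(\omega(\lambda^{(m)})/m\big)+O(m^{-1/2}).
\]
The power sums separate the points of the compact set $\hO_1$, and the convergence follows.

\textbf{Vanishing of $\gamma$ for rational $\theta$.} Some box $(i,j)\notin\eta$ has content zero, and the chain never adds it. Hence $\lambda^{(m)}$ stays in the union of the first $i-1$ rows and the first $j-1$ columns. This forces $\gamma=0$.

\textbf{Vanishing of $\gamma$ for irrational $\theta$.} The chain started at $(1)$ visits $\eta$ with positive probability, so we may take $\eta=(1)$. Theorem~\ref{th:KOO} applies to
\[
\varphi(\varnothing)=1,\qquad\varphi(\lambda)=\frac{\theta\,[\lambda/(1)]^2}{(\abs\lambda-1)!\,H'_\lambda},
\]
since the transition probabilities equal $\psi(\lambda,\square)\varphi(\lambda+\square)/\varphi(\lambda)$. It gives $\varphi(\lambda)=\int P_\lambda\,d\z_{(1)}$.

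For $\omega=(a,b,\delta)$ put $\omega^0=(a,b,\delta-\gamma)$. Then $P_\lambda(\omega)=(e^{\gamma\partial_1}P_\lambda)(\omega^0)$, and $\partial_1$ is adjoint to multiplication by $\theta p_1$. By \eqref{eq:OO},
\[
H'_\lambda P_\lambda(\omega)=\sum_{\mu\subset\lambda}(\theta\gamma)^{\abs\lambda-\abs\mu}P^*_\mu(\lambda)\frac{P_\mu(\omega^0)}{\norm{P_\mu}^2}.
\]
All terms are non-negative, so \eqref{eq:mono} yields $H'_{\lambda+\square}P_{\lambda+\square}\ge\theta\gamma H'_\lambda P_\lambda$. Integrating, we get
\begin{equation}\label{eq:Y}
Y_m:=\frac1{\varphi(\lambda^{(m)})}\int\gamma P_{\lambda^{(m)}}\,d\z_{(1)}\le\frac{c(\square)^2}{\theta m}
\end{equation}
for every box $\square$ that can be added to $\lambda^{(m)}$.

By the Pieri rule, $Y_m$ is a martingale with values in $[0,1]$ and mean $\int\gamma\,d\z_{(1)}$. If some box is never added, then a minimal such box is addable at all large times. If all boxes are added, then infinitely often a box with $\abs c\le1$ is addable. In either case \eqref{eq:Y} gives $\liminf Y_m=0$. Hence $Y_m\to0$ and $\int\gamma\,d\z_{(1)}=0$.

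\textbf{The relation $l=\theta k$.} Fix $k,l$ with $z:=l-\theta k\ne0$. Let $\varkappa^{(m)}$ be the diagram obtained from $\lambda^{(m)}$ by deleting the first $k$ rows and the first $l$ columns. Given $\kappa>0$, choose $\kappa'>0$ small compared with $\kappa$, and $m_0$ large. Let $\tau$ be the first time $m\ge m_0$ at which one of the deleted rows or columns is shorter than $\kappa m$, or $\abs{\varkappa^{(m)}}>\kappa'm$.

For $m_0\le m<\tau$, the product \eqref{eq:kerov} telescopes to
\[
G_\lambda(u)=G_\varkappa(u-z)\prod_{i\le k}\frac{u-\lambda_i+\theta i}{u-\lambda_i+\theta(i-1)}\prod_{j\le l}\frac{u+\theta\lambda'_j-j}{u+\theta\lambda'_j-j+1},
\]
where $\lambda=\lambda^{(m)}$ and $\varkappa=\varkappa^{(m)}$. At the poles of the first factor, the two products are $1+O(1/m)$. Hence the next box falls in $\varkappa$ with probability
\[
\frac{s_m}m\big(1+O(1/m)\big),\qquad s_m=\abs{\varkappa^{(m)}}+\frac{z^2}\theta.
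\]
This is an approximate P\'olya urn. As $z\ne0$, the conditional Borel--Cantelli lemma gives $s_m\to\infty$ on $\{\tau=\infty\}$. When $s_m\ge2$ and $m<\tau$, we have
\[
\E\left(\frac{m+1}{s_{m+1}-1}\,\Big|\,\lambda^{(m)}\right)=\frac m{s_m-1}\big(1+O(m^{-2})\big).
\]
By the supermartingale convergence theorem, $m/s_m$ stays bounded on $\{\tau=\infty\}$.

Now suppose that the limit has exactly $k$ particles and $l$ holes. Since $\gamma=0$, we have $s_m=o(m)$, and $\tau=\infty$ for some rational $\kappa,\kappa'$ and some $m_0$. We have just shown that this has probability zero.
\end{proof}

\subsection{Passage to the limit in the Fock space}\label{ssec:fock}
\textbf{The Fock space}

Let $\F$ be the completion of the symmetric algebra of $\mathfrak h=L^2(\R_+,\alpha k\,dk)$, in which
\[
\langle g_1\cdots g_r,h_1\cdots h_r\rangle=\operatorname{per}\big(\langle g_i,h_j\rangle\big)
\]
and products of different lengths are orthogonal. The map $g\mapsto e^g$ from $\mathfrak h$ to $\F$ is continuous, and $\norm{e^g}^2=e^{\norm g^2}$. For each $\eps>0$, the algebra homomorphism
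\[
p_j\mapsto\sqrt{j/\eps}\;k^{-1/2}\,\mathbf 1_{((j-1)\eps,j\eps]}(k)
\]
extends to an isometric embedding of $\overline\Lambda$ in $\F$. For $v_\eps\in\overline\Lambda$ and $v\in\F$, we write $v_\eps\to v$ if the images of $v_\eps$ under these embeddings converge to $v$.

To vectors $v=\sum v_\lambda P_\lambda$ and $w=\sum w_\lambda P_\lambda$ in $\overline\Lambda$ we attach the complex measure $\m_\eps[v,w]$ on $\hO$ that has mass $v_\lambda\overline{w_\lambda}\norm{P_\lambda}^2$ at the point $\eps\,\omega(\lambda)$. Its total variation is at most $\norm v\norm w$. We abbreviate $\m_\eps[v]=\m_\eps[v,v]$.

For $\eta\ne\varnothing$, let $\widehat\z_\eta$ be the image of the measure
\[
\frac{s^{\abs\eta-1}e^{-2s}}{(\abs\eta-1)!}\,ds\otimes\z_\eta(d\omega)
\]
under the map $(s,\omega)\mapsto s\omega$ from $\R_+\times\hO_1$ to $\hO$.

\begin{proposition}\label{pr:main}
There is a sesquilinear map $(v,w)\mapsto\m[v,w]$ from $\F\times\F$ to complex measures on $\hO$, of norm at most one, such that
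\[
\m_\eps[v_\eps,w_\eps]\to\m[v,w]\quad\text{weakly whenever }v_\eps\to v,\ w_\eps\to w.
\]
A Borel subset of $\hO\setminus\{0\}$ that is null for all $\widehat\z_\eta$ is null for all $\m[v,w]$.
\end{proposition}

\begin{proof}
Define a homomorphism $T:\Lambda\to\F$ by
\[
Tp_r=\frac{k^{r-1}e^{-k}}{(r-1)!}\in\mathfrak h.
\]
Its image is dense, because the Laguerre functions are complete. Its discrete counterpart is the substitution $x\mapsto\eps x/(1-\xi x)$ in every variable, where $\xi=e^{-\eps}$. This is the homomorphism $T_\eps:\Lambda\to\overline\Lambda$ given by
\[
T_\eps p_r=\eps^r\sum_{j\ge r}\binom{j-1}{r-1}\xi^{j-r}p_j=\eps^re^{\xi L}p_r.
\]
By dominated convergence, $T_\eps p_r\to Tp_r$. Hence $T_\eps F\to TF$ for all $F\in\Lambda$.

Since $L$ is a derivation, $T_\eps P_\mu=\eps^{\abs\mu}e^{\xi L}P_\mu$. Comparing \eqref{eq:L} with the Pieri rule and using \eqref{eq:OO}, we obtain
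\begin{equation}\label{eq:amplitude}
T_\eps P_\mu=\eps^{\abs\mu}\sum_{\lambda\supset\mu}\xi^{\abs\lambda-\abs\mu}\,[\lambda/\mu]\,\frac{P^*_\mu(\lambda)}{H_\lambda}\,P_\lambda.
\end{equation}
Let $\mu,\nu\ne\varnothing$ and $d=\abs\mu+\abs\nu$. By \eqref{eq:amplitude}, \eqref{eq:LR} and \eqref{eq:chainlaw}, the mass that $\m_\eps[T_\eps P_\mu,T_\eps P_\nu]$ gives to a partition $\lambda$ of $m$ is
\[
\sum_\eta c^\eta_{\mu\nu}\frac{[\eta/\mu][\eta/\nu]}{H'_\eta}\;\eps^d\xi^{2m-d}\binom{m-1}{\abs\eta-1}\P_\eta(\lambda^{(m)}=\lambda).
\]
The sum over $\eta$ is finite. The term with index $\eta$ has total variation $O(\eps^{d-\abs\eta})$, so only the terms with $\abs\eta=d$ survive. For these, the sum over $m$ is a Riemann sum in $s=\eps m$. Proposition~\ref{pr:growth} now shows that the measures converge weakly to
\begin{equation}\label{eq:explicit}
\m[TP_\mu,TP_\nu]=\sum_{\abs\eta=\abs\mu+\abs\nu}c^\eta_{\mu\nu}\frac{[\eta/\mu][\eta/\nu]}{H'_\eta}\,\widehat\z_\eta.
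\end{equation}
Further, $\m_\eps[1]$ is the unit mass at $0$, and $\m_\eps[1,T_\eps P_\nu]=0$ for $\nu\ne\varnothing$.

This defines $\m$ on $T\Lambda\times T\Lambda$. The bound on the total variation passes to the limit, so $\m$ extends to $\F\times\F$ by continuity. The same bound, being uniform in $\eps$, gives the convergence for arbitrary $v_\eps\to v$ and $w_\eps\to w$. The statement about null sets holds on $T\Lambda\times T\Lambda$ by \eqref{eq:explicit}, and it is preserved by limits in total variation.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:limit} and \ref{th:packets}]
Put $g_\eps=\sum_{j\ge1}u^\eps_jp_j$, and let $g\in\mathfrak h$ be the restriction of $\hat f$ to $\R_+$. Then $\norm g^2=\sigma(f)$. Condition \eqref{eq:approx} says that $g_\eps\to g$, whence $e^{g_\eps}\to e^g$. By the Cauchy identity,
\[
e^{g_\eps}=\sum_\lambda\frac{P_\lambda(\rho)}{\norm{P_\lambda}^2}P_\lambda.
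\]
So the law of $\eps\,\omega(\lambda)$ under the Jack measure is $e^{-\norm{g_\eps}^2}\m_\eps[e^{g_\eps}]$. By Proposition~\ref{pr:main}, it converges on $\hO$ to
\[
\M_f:=e^{-\sigma(f)}\m[e^g],
\]
which depends continuously on $f$ in total variation.

By Propositions~\ref{pr:growth} and~\ref{pr:main}, the set $\{\gamma>0\}$ is $\M_f$-null. Hence the convergence takes place in $\Omega$. By homogeneity of the Jack polynomials,
\[
\sum_\lambda\mathcal{M}_{u^\eps}(\lambda)e^{-s\eps\abs\lambda}=\exp\Big(\alpha\sum_{j\ge1}j\abs{u^\eps_j}^2(e^{-sj\eps}-1)\Big),\qquad s\ge0,
\]
and the limit $\eps\to0$ identifies the law of $\delta$. In particular, $\M_f(\{0\})=e^{-\sigma(f)}$.

The same two propositions show that, $\M_f$-almost surely, a configuration with $k<\infty$ particles and $l<\infty$ holes satisfies $k=\alpha l$. For irrational $\alpha$ this means $\omega=0$. For rational $\alpha$, each growth process stays in a finite union of rows and columns. So all $\widehat\z_\eta$, and therefore $\M_f$, are concentrated on finite configurations. This proves Theorem~\ref{th:packets}.
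\end{proof}

\section{Proof of Theorem \ref{th:BO} and Corollary \ref{cor:rate}}\label{sec:BO}
Applying Theorem~\ref{th:limit} to the symbols $f(t/(R\eps))$ in two ways, we see that $\M_{f(\cdot/R)}$ is the image of $\M_f$ under $\omega\mapsto\omega/R$. It is therefore enough to prove \eqref{eq:BO} for $R=1$. From now on $\eps=1/n$.

For $v\in\overline\Lambda$ put
\[
\norm v_n^2=\sum_\lambda\abs{v_\lambda}^2\norm{P_\lambda}^2\A_\lambda(n).
\]
Macdonald's orthogonality relations \cite[VI, (10.35)--(10.37)]{Ma} give, for every $\beta>0$,
\begin{equation}\label{eq:parseval}
\norm v_n^2=\E^n_\beta\abs{v(z_1,\dots,z_n)}^2,
\end{equation}
provided that the series of homogeneous components of $v$ converges uniformly on the torus. This is the case for all vectors below.

For a continuous rapidly decreasing function $g$ on $[0,\infty)$, define
\[
S_ng=\sum_{j\ge1}\frac1ng\Big(\frac jn\Big)p_j,
\]
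and extend $S_n$ multiplicatively to polynomials and exponentials in such functions. Then $S_nv\to v$ for all these vectors $v$.

Let $f\in C^\infty_c(\R)$ be real and $g=\hat f|_{\R_+}$. For large $n$, \eqref{eq:parseval} reads
\begin{equation}\label{eq:prelimit}
\E_\beta^n\exp\Big(\sum_{j=1}^nf(nt_j)-\hat f(0)\Big)=\norm{S_ne^g}_n^2.
\end{equation}
We need the following estimate, which is proved in Section~\ref{sec:moments}.

\begin{lemma}\label{le:moments}
For all $\beta,s>0$ there is a constant $C(\beta,s)$ with the following property. If $h$ is a complex $C^1$ function on the circle with zero mean and $\abs{h'(t)}\le sn(1+n\abs t)^{-2}$ for $\abs t\le\pi$, then
\[
\E^n_\beta\exp\Big|\sum_jh(t_j)\Big|\le C(\beta,s).
\]
\end{lemma}

By Lemma~\ref{le:moments} and the convergence theorem of \cite{KS}, the left-hand side of \eqref{eq:prelimit} tends to $\E_\beta e^{\overline S_f}$. It remains to prove that
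\begin{equation}\label{eq:goal}
\norm{S_nv}_n^2\to\int\A_1\,d\m[v]
\end{equation}
for $v=e^g$.

\begin{lemma}\label{le:pointwise}
If $\omega(\lambda^n)/n\to\omega\in\Omega$ and $b_1\ne1$, then $\A_{\lambda^n}(n)\to\A_1(\omega)$. The set $\{b_1=1\}$ is null for every $\m[v]$.
\end{lemma}
\begin{proof}
If $b_1>1$, both quantities vanish for large $n$. If $b_1<1$, then
\[
\log\A_{\lambda^n}(n)=\sum_{\square\in\lambda^n}\log\frac{\theta n+c(\square)}{\theta n+c(\square)+1-\theta}=\frac{\theta-1}n\sum_{\square\in\lambda^n}\frac1{\theta+c(\square)/n}+o(1).
\]
The summands on the right are bounded, and the convergence of $\omega(\lambda^n)/n$ is in $\ell^1$. So the limit is
\[
(\theta-1)\Big(\sum_i\int_0^{a_i}\frac{dx}{\theta+x}+\sum_j\int_0^{b_j}\frac{dx}{\theta-\theta x}\Big)=\log\A_1(\omega).
\]
The set $\{b_1=1\}$ meets every ray in at most one point, so it is null for all $\widehat\z_\eta$. Proposition~\ref{pr:main} applies.
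\end{proof}

\subsection{The case $\beta\le2$}\label{ssec:small}
Here $0\le\A_\lambda(n)\le1$, and \eqref{eq:goal} follows from Proposition~\ref{pr:main} and Lemma~\ref{le:pointwise}. Both sides of \eqref{eq:BO} are continuous in $f\in H^{1/2}(\R)$. This proves Theorem~\ref{th:BO} for $\beta\le2$.

\begin{proof}[Proof of Corollary \ref{cor:rate}]
We have $\Phi_f(R)=\int\A_R\,d\M_f$, and for $\alpha\ge1$ the function $\A_R(\omega)$ increases to $1$ with $R$. Let $\alpha>1$. Since $\alpha-1\ge1-\theta>0$, we have
\[
\A_R\le(1+\delta/R)^{\theta-1},\qquad\text{and}\qquad\A_R\ge e^{-2(\alpha-1)\delta/R}\ \text{ if }\delta\le R/2.
\]
So $1-\A_R$ is comparable to $\min(1,\delta/R)$. The function $\min(1,\cdot)$ is subadditive and $\delta$ is compound Poisson, so the mean of $\min(1,\delta/R)$ is at most $\alpha I_f(R)$. The event that the Poisson sum has exactly one term contributes $\alpha e^{-\sigma(f)}I_f(R)$.
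\end{proof}

\subsection{The case $\beta>2$}\label{ssec:large}
Now $\alpha<1$, and $\A_\lambda(n)$ is large when $\lambda$ has columns of length close to $n$. There may be several of them at once. We show that such diagrams are rare by comparing them with diagrams whose long columns have been lengthened and moved apart.

\begin{lemma}\label{le:UI}
Fix a partition $\mu$, a number $K$, and $r>1$ with $r(1-\alpha)<1$. Let $W(\lambda)$ be the mass that $\m_\eps[T_\eps P_\mu]$ gives to $\lambda$. Then
\[
\limsup_{n\to\infty}\sum_{\abs\lambda\le Kn}W(\lambda)\A_\lambda(n)^r<\infty.
\]
\end{lemma}
\begin{proof}
The constants below depend on $\mu,K,r,\beta$. Let $\lambda\supset\mu$ have at most $n$ rows and at most $Kn$ boxes. Let $\ell_1,\dots,\ell_k$ be the column lengths exceeding $n/2$, so that $k\le2K$, and let $\varkappa$ be formed by the other columns. A box in row $i$ contributes a factor at most $1+(1-\alpha)/(n-i+\alpha)$ to $\A_\lambda(n)$. Therefore
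\begin{equation}\label{eq:Abound}
\A_\lambda(n)\le C\prod_{j\le k}\Big(\frac{n-\ell_j+1}n\Big)^{\alpha-1}.
\end{equation}

Let $\mathcal E(k,\varkappa)$ be the set of the $n^k$ diagrams $\tilde\lambda$ obtained by replacing each $\ell_j$ with an integer $\tilde\ell_j$ such that
\[
2(k-j+1)n<\tilde\ell_j\le2(k-j+1)n+n.
\]
We claim that $W(\lambda)\le CW(\tilde\lambda)$ for all $\tilde\lambda\in\mathcal E(k,\varkappa)$. By \eqref{eq:amplitude},
\[
W(\lambda)=\eps^{2\abs\mu}\xi^{2(\abs\lambda-\abs\mu)}P^*_\mu(\lambda)^2\,\frac{[\lambda/\mu]^2}{H_\lambda H'_\lambda}.
\]
When $\lambda$ is replaced with $\tilde\lambda$, the power of $\xi$ changes by a bounded factor, and $P^*_\mu$ does not decrease, by \eqref{eq:mono}. In the last fraction, the boxes of $\varkappa$ contribute equally for $\lambda$ and $\tilde\lambda$. Column $j\le k$ contributes $U_j(\ell_j)/E_j(\lambda)$, where
\begin{align*}
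U_j(\ell)&=\prod_{i=\mu'_j+1}^{\ell}c(i,j)^2\Big/\prod_{i=0}^{\ell-1}(\theta i+1)(\theta i+\theta),\\
E_j(\lambda)&=\prod_{\square\text{ in column }j}\Big(1+\frac{\mathsf a}{\theta\mathsf l+1}\Big)\Big(1+\frac{\mathsf a}{\theta\mathsf l+\theta}\Big).
\end{align*}
For $\ell\ge n/2$ we have $U_j(\ell+1)=U_j(\ell)(1+O(1/n))$, so $U_j(\ell_j)\le CU_j(\tilde\ell_j)$. Clearly $E_j(\lambda)\ge1$. In column $j$ of $\tilde\lambda$, a box with a non-zero arm has leg at least $n$, and the arms sum to at most $\abs{\tilde\lambda}\le Cn$. Hence $E_j(\tilde\lambda)\le C$. This proves the claim.

As $r(1-\alpha)<1$, the $r$-th power of the right-hand side of \eqref{eq:Abound}, summed over $\ell_1,\dots,\ell_k$, is at most $Cn^k$. So the diagrams with given $k$ and $\varkappa$ contribute at most $C\sum_{\tilde\lambda\in\mathcal E(k,\varkappa)}W(\tilde\lambda)$. For fixed $k$ the sets $\mathcal E(k,\varkappa)$ are disjoint, and $\sum_\lambda W(\lambda)=\norm{T_\eps P_\mu}^2$ is bounded.
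\end{proof}

\textbf{Bounds for polynomials}

The function $w=1/(1-ix)$ maps the upper half-plane onto the disc $D=\{\abs{w-1/2}<1/2\}$. Write
\[
\int_0^\infty g(k)e^{ikx}dk=\Gamma_g(w).
\]
For $g=Tp_r$ we have $\Gamma_g=w^r$. For $g=\hat f|_{\R_+}$ with $f\in C_c^\infty(\R)$, the left-hand side is the Cauchy integral of $f$. So $\Gamma_g$ is holomorphic in $D$, smooth on $\overline D$, and vanishes at $0$.

Let $g$ be a linear combination of these functions, and let $\norm g_*=\max_{\overline D}\abs{\Gamma'_g}$. The norm $\norm g^2$ is proportional to the Dirichlet integral of $\Gamma_g$, so $\norm g\le C\norm g_*$. Evaluated at the points $e^{it_j}$, the vector $S_ng$ is $\sum_jh(t_j)$, where $h$ has zero mean. By the Poisson summation formula,
\[
\abs{h'(t)}\le n\sum_{l\in\Z}\frac{\norm g_*}{1+n^2(t+2\pi l)^2}\le\frac{Cn\norm g_*}{(1+n\abs t)^2},\qquad\abs t\le\pi.
\]
Lemma~\ref{le:moments} then gives, for each $s>0$,
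\begin{equation}\label{eq:expmoment}
\E^n_\beta\exp\big(s\abs{S_ng}/\norm g_*\big)\le C_s\quad\text{uniformly in $n$ and $g\ne0$}.
\end{equation}
In particular, $\sup_n\norm{S_nTF}_n<\infty$ for every $F\in\Lambda$.

\textbf{Proof of \eqref{eq:goal} for $v=TF$}

Expanding $j^{r-1}$ in the polynomials $\binom{j-1}{i-1}$, $i\le r$, we find that $S_nTF=T_\eps F_n$, where $F_n\to F$ in a finite-dimensional subspace of $\Lambda$. By Lemma~\ref{le:UI}, the functions $\A_\lambda(n)$ restricted to $\{\abs\lambda\le Kn\}$ are uniformly integrable with respect to $\m_\eps[S_nTF]$.

The operator $P_\lambda\mapsto n^{-1}\abs\lambda P_\lambda$ is a derivation, and it takes $S_nTp_r$ to $S_nTLp_r$. Hence it takes $S_nTF$ to $S_nTLF$. The diagrams with $\abs\lambda>Kn$ thus contribute at most
\[
K^{-2}\norm{S_nTLF}_n^2\le CK^{-2}
\]
to $\norm{S_nTF}_n^2$. Together with Proposition~\ref{pr:main} and Lemma~\ref{le:pointwise}, this proves \eqref{eq:goal} for $v=TF$.

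\textbf{Proof of \eqref{eq:goal} for $v=e^g$}

Approximate $\Gamma_g$ in $C^1(\overline D)$ by a polynomial $\Gamma_{g_1}$ vanishing at $0$, and then approximate $e^{g_1}$ by a Taylor polynomial in $g_1$. By \eqref{eq:parseval} and \eqref{eq:expmoment}, for each $\kappa>0$ this produces $F\in\Lambda$ with
\[
\sup_n\norm{S_n(e^g-TF)}_n\le\kappa.
\]
Proposition~\ref{pr:main}, Lemma~\ref{le:pointwise} and Fatou's lemma give $\int\A_1\,d\m[e^g-TF]\le\kappa^2$. Both $\norm{\cdot}_n$ and $v\mapsto(\int\A_1d\m[v])^{1/2}$ satisfy the triangle inequality. Using \eqref{eq:goal} for $TF$, we conclude that
\[
\limsup_{n\to\infty}\Big|\norm{S_ne^g}_n-\Big(\int\A_1\,d\m[e^g]\Big)^{1/2}\Big|\le2\kappa.
\]
Since $\kappa$ is arbitrary, Theorem~\ref{th:BO} follows. \qed

\section{Proof of Lemma \ref{le:moments}}\label{sec:moments}
For $0<t\le\pi$, let $N(t)$ be the number of points $t_j$ in $(0,t]$, minus $nt/2\pi$. For negative $t$ use the arc $(t,0]$ and reverse the sign. We show below that, for every $s>0$,
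\begin{equation}\label{eq:count}
\log\E^n_\beta\,e^{s\abs{N(t)}}\le C_s\log(2+n\abs t).
\end{equation}
This suffices. Indeed, $\sum_jh(t_j)=-\int h'(t)N(t)\,dt$. Apply H\"older's inequality with the weight $n(1+n\abs t)^{-2}dt$, which has mass between $1$ and $2$ and integrates $\log(2+n\abs t)$ to a bounded quantity.

We use the Pr\"ufer phases of the Killip--Nenciu model \cite{KN}, in the form given in \cite[Section 2]{KS}. Let $\zeta_k$, $k\ge0$, be independent rotation-invariant points of the unit disc with $\P(\abs{\zeta_k}^2>x)=(1-x)^{\theta(k+1)}$. For $t>0$ set
\[
\phi_0=t,\qquad\phi_{k+1}=\phi_k+t+\Delta_k,\qquad\Delta_k=2\operatorname{Im}\log\frac{1-\zeta_k}{1-\zeta_ke^{i\phi_k}}.
\]
The ensemble can be realized so that the number of its points in $(0,t]$ differs from $\phi_{n-1}/2\pi$ by at most $1$. The map $\phi_k\mapsto\phi_k+\Delta_k$ is increasing and fixes the multiples of $2\pi$. The variable $\Delta_k$ has conditional mean zero, and $\abs{\Delta_k}\le2\pi\abs{\zeta_k}$. Hence
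\begin{equation}\label{eq:step}
\E\big(e^{\pm s\Delta_k}\mid\phi_k\big)\le e^{C_s/(k+1)}.
\end{equation}

Put $c=e^{-2\pi s}$ and $k_0=\min(n-1,\lfloor c/t\rfloor)$. If $t>c$, then $k_0=0$ and $\phi_{k_0}\le\pi$. Suppose that $t\le c$. When $\phi_k$ first reaches the level $2\pi j$, it exceeds it by at most $t$. From then on $\phi_k-2\pi j$ is a non-negative submartingale, whose conditional mean up to time $k_0$ is at most $2c$. By Doob's inequality, the next level is reached by time $k_0$ with conditional probability at most $c/\pi$. Thus
\[
\P(\phi_{k_0}\ge2\pi j)\le(c/\pi)^j,\qquad j\ge0.
\]
In both cases $\phi_{k_0}\ge0$ and $\E e^{s\phi_{k_0}}\le C_s$. Applying \eqref{eq:step} to the remaining steps, we obtain
\[
\log\E\,e^{\pm s(\phi_{n-1}-nt)}\le C_s+C_s\sum_{k_0\le k<n-1}\frac1{k+1}\le C_s'\log(2+nt).
\]
This proves \eqref{eq:count}. \qed

\section{Concluding remarks}
\subsection{The limiting measure for irrational $\alpha$}
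For irrational $\alpha$ only the box $(1,1)$ has content zero, and all the measures $\M_f$ can be described with one reference measure. Indeed, $[\lambda/\mu]=[\lambda/(1)]/[\mu/(1)]$ for $\mu\ne\varnothing$. Moreover, $\eps^{\abs\mu}P^*_\mu(\lambda)\to P_\mu(\omega)$ when $\eps\,\omega(\lambda)\to\omega$ \cite{KOO}. Let $\mathfrak Z$ be the image of $\alpha s^{-1}ds\otimes\z_{(1)}$ under $(s,\omega)\mapsto s\omega$. Inserting these facts into \eqref{eq:amplitude}, and using \eqref{eq:chainlaw} with $\eta=(1)$, we get
\[
\m[TP_\mu,TP_\nu]=\Psi_\mu\Psi_\nu\,\mathfrak Z,\qquad\Psi_\mu(\omega)=\frac{e^{-\delta}P_\mu(\omega)}{[\mu/(1)]}.
\]
Hence $TP_\mu\mapsto\Psi_\mu$ extends to an isometry $U$ from the orthogonal complement of $1$ in $\F$ to $L^2(\mathfrak Z)$. Away from $\omega=0$,
\[
\M_f=e^{-\sigma(f)}\abs{U(e^g-1)}^2\,\mathfrak Z,\qquad g=\hat f|_{\R_+}.
\]

\subsection{Duality}
The automorphism $p_j\mapsto(-1)^{j-1}\alpha p_j$ takes $P_\lambda$ to a multiple of the Jack polynomial with index $\lambda'$ and parameter $1/\alpha$ \cite[VI.10]{Ma}. Exchanging particles and holes therefore turns $\M_f$ with parameter $\alpha$ into $\M_{-\alpha f}$ with parameter $1/\alpha$. By Theorem~\ref{th:BO}, one random configuration gives the Laplace functionals of both the sine-$\beta$ and the sine-$4/\beta$ process.

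For the dual pair $\beta=1,4$, Gorbunov also asked which Jack measures are Pfaffian \cite[Question 6.1]{Go}. We have not settled that question. It has the following analogue in the limit.

\begin{question}
For which $f$ do the particles under $\M_f$ form a Pfaffian point process when $\alpha=2$ or $\alpha=1/2$?
\end{question}

\end{document}
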